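\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZK}{\mathbb Z_K}
\newcommand{\mP}{\mathfrak P}
\newcommand{\fq}{\mathfrak q}

\begin{document}

\title[Fermat's Last Theorem and exceptional units]{Fermat's Last Theorem over
$\Q(\sqrt5)$\\ and other fields with exceptional units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Fermat's Last Theorem over $\Q(\sqrt5)$ for every exponent $n\ge4$. We
also prove the asymptotic Fermat's Last Theorem over every cyclic cubic field
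that contains an exceptional unit, and over every layer of the cyclotomic
$\Z_3$-extension of $\Q$. In all these fields a solution to the unit equation
obstructs the modular method. We remove the obstruction by applying quadratic
reciprocity in $K(\zeta_p)$, and by comparing the resulting conditions for two
different exponents through the residue theorem in characteristic $2$. This part
of the argument uses no modularity and applies to fields of any signature. For
infinitely many odd degrees, including $3$, $5$, $7$, $9$, $11$ and $13$, it
extends the $S$-unit criterion of \c{S}eng\"un and Siksek to fields in which $2$
is inert.
\end{abstract}

\maketitle

\section{Introduction}

Jarvis and Meekin \cite{JM} carried Wiles' proof of Fermat's Last Theorem over
to $\Q(\sqrt2)$. Freitas and Siksek \cite{FS2} then treated $\Q(\sqrt m)$ for all
squarefree $3\le m\le23$ other than $5$ and $17$, and Freitas and Kraus \cite{FK}
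have recently handled all large prime exponents over a density one set of real
quadratic fields. For $\Q(\sqrt5)$, the real quadratic field of smallest
discriminant, only partial results have been obtained. Kraus \cite{Kraus} settled
the primes $5\le p<10^7$. Chen, Efemwonkieke and Sun \cite{CES} settled the primes
in certain congruence classes, by combining the modular method with quadratic
reciprocity.

The difficulty is that the golden ratio is an \emph{exceptional unit}, that is, a
unit $\lambda$ such that $1-\lambda$ is also a unit. The curve
$Y^2=X(X-1)(X-\lambda)$ then has full $2$-torsion and discriminant $16$ times a
unit, and level lowering does not tell it apart from a Frey curve. A field with an
exceptional unit has no prime with residue field $\F_2$, and it fails the criteria
of Freitas and Siksek \cite{FS} and of \c{S}eng\"un and Siksek \cite{SS}. To our
knowledge, the Fermat equation has not been resolved for all large prime exponents
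over any such field, even under the conjectures assumed in \cite{SS}. In this
paper we do this for infinitely many such fields.

\begin{theorem}\label{thm:five}
Let $n\ge4$. The equation $x^n+y^n=z^n$ has no solutions in $\Q(\sqrt5)$ with
$xyz\ne0$.
\end{theorem}

Our other results need some notation. Let $K$ be a number field of degree $d$ with
ring of integers $\ZK$. We suppose throughout that $2$ is inert in $K$, and we
write $\mP=2\ZK$ and $S=\{\mP\}$. We study the equation
\begin{equation}\label{eqn:Fermat}
x^p+y^p+z^p=0
\end{equation}
with prime exponent $p\ge5$. A solution $(a,b,c)\in K^3$ is \emph{non-trivial} if
$abc\ne0$. The \emph{asymptotic Fermat's Last Theorem} over $K$ is the statement
that there are no non-trivial solutions for large $p$. We call a non-trivial
solution \emph{odd} if $\ord_\mP(a)=\ord_\mP(b)=\ord_\mP(c)$, and \emph{even}
otherwise. It is the odd solutions that exceptional units imitate.

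We call an odd integer $d\ge3$ \emph{admissible} if either
\begin{itemize}
\item $d$ is a prime power and $2$ is a primitive root modulo $d$, or
\item $2^d-1$ is prime.
\end{itemize}
For example $3$, $5$, $7$, $9$, $11$, $13$, $17$, $19$ are admissible, and so are
all powers of $3$ and of $5$. The next theorem is unconditional, and it holds
whatever the signature of $K$.

\begin{theorem}\label{thm:odd}
Let $K$ be a number field of degree $d$ in which $2$ is inert. Let $(a,b,c)$ be an
odd solution to \eqref{eqn:Fermat} over $K$, with prime exponent $p\ge5$.
\begin{enumerate}
\item[(i)] If $d=2$, then $t=-(a/c)^p$ satisfies $\ord_\mP(t^2-t+1)\ge2$.
\item[(ii)] If $d$ is admissible, then $p\le B_d$, where $B_d$ depends only on $d$.
\end{enumerate}
\end{theorem}

Odd solutions do occur for $d=2$, as $(1,\zeta_3,\zeta_3^2)$ shows. Part (i) says
that modulo $4$ they all resemble this one. Part (ii) lets an inert prime above
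$2$ play the part of the degree one prime in \cite[Theorem 1.1]{SS}.

\begin{theorem}\label{thm:crit}
Let $K$ be a number field of admissible degree in which $2$ is inert. If $K$ is
not totally real, assume Conjectures 3.1 and 4.1 of \cite{SS} for $K$. Suppose
that every solution to
\begin{equation}\label{eqn:sunit}
\lambda+\mu=1,\qquad \lambda,\,\mu\in\OO_S^\times
\end{equation}
satisfies $\max\{\lvert\ord_\mP(\lambda)\rvert,\lvert\ord_\mP(\mu)\rvert\}\le4$.
Then the asymptotic Fermat's Last Theorem holds over $K$.

The hypothesis on \eqref{eqn:sunit} is satisfied if $K$ has odd narrow class
number, or if $K$ is totally real and has units of all signatures.
\end{theorem}

The two conjectures are a form of Serre's modularity conjecture and of the
Eichler--Shimura conjecture. They are used nowhere else in our theorems.

\subsection{Differences from earlier uses of reciprocity}
Quadratic reciprocity was applied to the Fermat equation by Terjanian \cite{Ter},
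and it was combined with the modular method in \cite{CS} and \cite{CES}. The last
of these is the work closest to ours. There the reciprocity law excludes some
congruence classes of exponents. Two further steps allow us to reach all of them.
\begin{enumerate}
\item[(i)] We use a family of Hilbert symbols that grows with $p$. If $u^p+v^p=1$,
these are the symbols $(1-\zeta_p^iu,\,1-\zeta_p^jv)$ over $K(\zeta_p)$. They are
translates of the element of $K_2$ of the Fermat curve found by Ross \cite{Ross}.
Each is trivial away from $2$, so reciprocity forces a certain Dedekind sum in
characteristic $2$ to have trace zero.
\item[(ii)] We cannot evaluate these sums in general. However, for two exponents
$n$, $n'$ and an index $i$ with $\ord_2(2i)=\ord_2(n-n')$, we can arrange for the
difference of the two sums to be a single residue. For quadratic fields we compare
$p$ with the exponent $1$. In odd degree we compare two putative prime exponents
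with each other.
\end{enumerate}
Because of this last comparison the constant $B_d$ is ineffective. Admissibility
enters only through Lemma~\ref{lem:span}, a statement about finite fields. We have
not been able to prove Theorem~\ref{thm:odd}(ii) for every odd $d$.

\subsection{Cyclic fields}
Freitas, Kraus and Siksek \cite{FKS2} proved the asymptotic Fermat's Last Theorem
over the layers of the cyclotomic $\Z_\ell$-extension of $\Q$ for non-Wieferich
primes $\ell\ge5$. They observed that exceptional units block the case $\ell=3$.
For that case Dieulefait and Golfieri Madriaga \cite{DG} excluded primitive
solutions with large $p\equiv2\pmod3$.

\begin{corollary}\label{cor:cyclic}
The asymptotic Fermat's Last Theorem holds unconditionally over
\begin{enumerate}
\item[(i)] every cyclic field of odd prime degree $\ell$ that contains an
exceptional unit, provided $2$ is a primitive root modulo $\ell$;
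\item[(ii)] every layer $\Q(\zeta_{3^{m+1}})^+$, $m\ge1$, of the cyclotomic
$\Z_3$-extension of $\Q$.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases $K$ is totally real and cyclic of degree $d=\ell^m$, and $2$ is a
primitive root modulo $d$. The prime $2$ is inert: in (i) because there is no
residue field $\F_2$, and in (ii) because $2$ is a primitive root modulo
$3^{m+1}$. By Theorem~\ref{thm:crit} it is enough to find units of all signatures.

The group of signatures is free of rank one over $\F_2[\Gal(K/\Q)]$, and the
signatures of units form a submodule. Let $K_1$ be the subfield of index $\ell$.
By induction on $m$ we may assume that $K_1$ has units of all signatures. By
Lemma~\ref{lem:module} below, we need only one unit of $K$ whose signature is not
fixed by $\Gal(K/K_1)$.

In (ii), take $\zeta+\zeta^{-1}$ with $\zeta=\zeta_{3^{m+1}}$. This is a unit
whose trace to $K_1$ is zero. In (i), let $\lambda$ be an exceptional unit. If
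$\lambda$ and $1-\lambda$ both had constant sign, then all conjugates of $\lambda$
would lie in just one of $(-\infty,0)$, $(0,1)$, $(1,\infty)$. This is impossible
as $\lambda$ and $1-\lambda$ have norm $\pm1$.
\end{proof}

Part (i) covers $\Q(\zeta_7)^+$, $\Q(\zeta_{11})^+$ and $\Q(\zeta_{23})^+$. It
also covers all of Shanks' simplest cubic fields, since $-\rho$ is an exceptional
unit whenever $\rho^3-n\rho^2-(n+3)\rho-1=0$ with $n\in\Z$.

\section{Hilbert symbols on the Fermat curve}\label{sec:Hilbert}

All Hilbert symbols in this paper are quadratic. For their standard properties see
\cite[Chapter XIV]{Serre}. The first lemma is essentially Ross' computation of
tame symbols.

\begin{lemma}\label{lem:global}
Let $L$ be a number field and let $x$, $y\in L^\times$ satisfy $x^p+y^p=1$. Then
\[
\prod_{\fq\mid2}(1-x,1-y)_\fq=1 .
\]
\end{lemma}

\begin{proof}
Note that $x$, $y\ne1$. By Hilbert reciprocity it is enough to show that the
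symbol is trivial at the real places and at the odd primes. At a real place $x$
and $y$ cannot both exceed $1$, so the symbol is trivial there.

Let $\fq$ be an odd prime, and suppose first that $x$ and $y$ are $\fq$-integral.
If $1-x$ and $1-y$ are both $\fq$-units, the symbol is trivial. If, say,
$x\equiv1\pmod\fq$, then $y\equiv0\pmod\fq$, and $1-y$ is a square in $L_\fq$.

Otherwise $\ord_\fq(x)=\ord_\fq(y)=m<0$. The symbol is then the quadratic
character modulo $\fq$ of
\[
\left(-\frac{1-x}{1-y}\right)^m\equiv\left(-\frac xy\right)^m .
\]
Now $(-x/y)^p=1-y^{-p}\equiv1\pmod\fq$. So $-x/y$ has odd order modulo $\fq$, and
it is a square.
\end{proof}

Let $F/\Q_2$ be a finite unramified extension with ring of integers $\OO$ and
residue field $\kappa$. We write $\bar x$ for the reduction of $x\in\OO$, and
$[\bar x]$ for its Teichm\"uller lift. Define $\delta:\OO^\times\to\kappa$ by
\[
x\equiv[\bar x]\,(1+2\delta(x))\pmod4 .
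\]
This is a homomorphism, so it vanishes on squares and on roots of unity of odd
order. It is compatible with unramified extensions of $F$, and $\delta(-1)=1$. We
shall make constant use of the following two rational functions over $\F_2$:
\[
D(X)=\frac{X}{1+X},\qquad H(X)=D(X)+D(X)^2=\frac{X}{(1+X)^2}.
\]

\begin{lemma}\label{lem:local}
Let $x$, $y\in\OO^\times$.
\begin{enumerate}
\item[(i)] We have $(x,y)=(-1)^{\Tr_{\kappa/\F_2}(\delta(x)\delta(y))}$.
\item[(ii)] If $\bar x=\alpha^2\ne1$, then
$\delta(1-x)=D(\alpha)+\delta(x)D(\alpha)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is classical, and we recall the short proof. For $z\in\OO$ the field
$F(\sqrt{1-4z})$ is the splitting field of $X^2-X+z$. It is therefore unramified,
and it is non-trivial exactly when $\bar z$ has trace $1$. Hence
\begin{equation}\label{eqn:unram}
(1-4z,\gamma)=(-1)^{\Tr_{\kappa/\F_2}(\bar z)\ord(\gamma)}
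\qquad(\gamma\in F^\times).
\end{equation}
As Teichm\"uller lifts are squares, $(x,y)$ depends only on $\delta(x)$ and
$\delta(y)$, and it is trivial if $\delta(x)=0$. So we may take $x=1-2x_1$ and
$y=1-2y_1$, where $x_1$ is a unit. Put $\gamma=1-4x_1y_1$. Then
$x/\gamma+2x_1y/\gamma=1$. Using $(x,2x_1)=1$ and \eqref{eqn:unram} we obtain
\[
1=(x/\gamma,\,2x_1y/\gamma)=(x,y)\,(\gamma,2)
=(x,y)\,(-1)^{\Tr_{\kappa/\F_2}(\bar x_1\bar y_1)} .
\]

For (ii) put $w=[\alpha]$. Then
\[
1-x\equiv(1-w)^2+2\bigl(w-w^2-w^2\delta(x)\bigr)\pmod4 .
\]
Dividing by the square $(1-w)^2$ gives
$\delta(1-x)=(\alpha+\alpha^2+\alpha^2\delta(x))/(1+\alpha)^2$, as required.
\end{proof}

Let $k$ be a finite field of characteristic $2$, and write $\Tr$ for the trace
from $k$ to $\F_2$. Given $\alpha$, $\beta\in k^\times$, elements $r$, $s\in k$,
and integers $i$, $j$, define
\begin{equation}\label{eqn:F}
F_{i,j}(X)=\bigl(D(\alpha X^i)+rD(\alpha X^i)^2\bigr)
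\bigl(D(\beta X^j)+sD(\beta X^j)^2\bigr)\in k(X).
\end{equation}
Let $n$ be an odd positive integer with $\alpha^n\ne1$ and $\beta^n\ne1$. Then
$F_{i,j}$ has no pole at an $n$-th root of unity in $\overline k$, and we put
\[
\Sigma_n(i,j)=\sum_{\zeta^n=1}F_{i,j}(\zeta)\in k .
\]

Now let $(a,b,c)$ be an odd solution to \eqref{eqn:Fermat}, and let $k=\ZK/\mP$.
The elements $u=-a/c$ and $v=-b/c$ are units at $\mP$ and satisfy $u^p+v^p=1$. We
attach to the solution the quadruple $(\alpha,\beta,r,s)$ given by
\begin{equation}\label{eqn:data}
\alpha^2=\bar u,\qquad\beta^2=\bar v,\qquad r=\delta(u),\qquad s=\delta(v).
\end{equation}
Then $\alpha^p+\beta^p=1$, so $\alpha^p\ne1$ and $\beta^p\ne1$. Put $t=u^p$. As
$p$ is odd, $\delta(t)=r$ and $\delta(1-t)=s$. Thus Lemma~\ref{lem:local}(ii)
gives
\begin{equation}\label{eqn:quad}
r\theta^2+\theta+s=0,\qquad\text{where }\theta=D(\alpha^p).
\end{equation}

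\begin{proposition}\label{prop:recip}
For the quadruple attached to an odd solution with exponent $p$, and for all
integers $i$ and $j$,
\[
\Tr\Sigma_1(i,j)=\Tr\Sigma_p(i,j)=0 .
\]
\end{proposition}

\begin{proof}
Let $n=1$ or $p$. The algebra $K[X]/(X^n-1)$ is a product of number fields. Since
$X^n-1$ is separable modulo $2$, these fields are unramified at $2$, and their
residue fields at the primes above $2$ are the factors of $k[X]/(X^n-1)$.

Let $L$ be one of these fields, and let $\zeta\in L$ be the image of $X$. Put
$x=\zeta^{2i}u$ and $y=\zeta^{2j}v$, so that $x^p+y^p=1$. Let $\fq\mid2$ be a
prime of $L$ with residue field $\kappa$. At $\fq$ we have $\delta(x)=r$ and
$\delta(y)=s$, so by Lemma~\ref{lem:local}
\[
(1-x,1-y)_\fq=(-1)^{\Tr_{\kappa/\F_2}F_{i,j}(\bar\zeta)} .
\]
The sum of these exponents over all $L$ and all $\fq\mid2$ is $\Tr\Sigma_n(i,j)$.
It vanishes by Lemma~\ref{lem:global}.
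\end{proof}

\section{Comparing two exponents}\label{sec:compare}

In this section $k$ is any finite field of characteristic $2$, and
$(\alpha,\beta,r,s)$ is any quadruple as in \eqref{eqn:F}. Let $M$ be the order of
the cyclic group $\langle\alpha,\beta\rangle\subseteq k^\times$. Note that $M$ is
odd. The argument below is modelled on the proof of Dedekind's reciprocity law by
residues \cite{RG}. What is special to characteristic $2$ is that $X^N-1$ has
multiple zeros for even $N$, and these cancel all the unwanted poles.

\begin{proposition}\label{prop:compare}
Let $n\ne n'$ be odd positive integers with $\alpha^n\ne1$ and $\beta^n\ne1$, and
put $e=\ord_2(n-n')$. Let $i_0$ and $j$ be coprime odd integers such that $Mi_0j$
divides $n-n'$, and put $i=2^{e-1}i_0$. Suppose that $z\in k^\times$ satisfies
$\alpha z^i=\beta z^j=1$. Then
\[
\Sigma_n(i,j)+\Sigma_{n'}(i,j)=
\begin{cases}
(r+s)\,H(z^n)&\text{if }e=1,\\
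r\,H(z^n)&\text{if }e\ge2.
\end{cases}
\]
\end{proposition}

\begin{proof}
As $n\equiv n'\pmod M$, both sums are defined. Write $F_{i,j}=PQ$, where $P$ and
$Q$ are the two factors in \eqref{eqn:F}. Consider the differential
\[
\omega=PQG\,\frac{dX}{X},\qquad
G=D(X^n)+D(X^{n'})=\frac{X^n+X^{n'}}{(1+X^n)(1+X^{n'})},
\]
on the projective line over $\overline k$. Its residues sum to zero.

The functions $P$ and $Q$ are regular at $0$ and $\infty$, and $G$ vanishes at
both points. So $\omega$ is regular there. Since $D(X^n)\,dX/X$ is the logarithmic
differential of $1+X^n$, and likewise for $n'$, the residues of $\omega$ at the
$n$-th and $n'$-th roots of unity add up to $\Sigma_n(i,j)+\Sigma_{n'}(i,j)$.

Any other pole $\xi$ satisfies $\alpha\xi^i=1$ or $\beta\xi^j=1$. Such a $\xi$ has
odd order, and that order divides $Mi_0$ or $Mj$. Hence $\xi^n=\xi^{n'}$, and this
value is not $1$ because $\alpha^n\ne1$ and $\beta^n\ne1$. Put $X=\xi(1+h)$ and
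$m=2^{e-1}$. Then $X^{n'-n}=1+h^{2m}+O(h^{4m})$, and so
\[
G=h^{2m}\bigl(H(X^n)+O(h^{2m})\bigr).
\]
If $\alpha\xi^i=1$, then $\alpha X^i=1+h^m+O(h^{2m})$, and therefore
$D(\alpha X^i)=h^{-m}+O(1)$. Squaring is additive, so
\[
P=rh^{-2m}+h^{-m}+O(1).
\]
In the same way, if $\beta\xi^j=1$, then
\[
Q=sh^{-2}+h^{-1}+O(1).
\]
Each of these poles has order at most $2m$. So $\omega$ is regular at $\xi$ unless
$\alpha\xi^i=\beta\xi^j=1$. As $i$ and $j$ are coprime, this happens only for
$\xi=z$.

It remains to find the residue at $z$. The function $H(X^n)/X=X^{n-1}/(1+X^n)^2$
is a square, so its expansion in $h$ has no linear term. Thus
$H(X^n)\,dX/X=(H(z^n)+O(h^2))\,dh$, and
\[
\omega=H(z^n)\,\bigl(r+h^m+O(h^2)\bigr)\bigl(sh^{-2}+h^{-1}+O(1)\bigr)\,dh .
\]
The residue is $(r+s)H(z^n)$ if $m=1$, and $rH(z^n)$ if $m\ge2$.
\end{proof}

\begin{corollary}\label{cor:orth}
Suppose there are infinitely many primes $p$ such that $\alpha^p\ne1$,
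$\beta^p\ne1$, and $\Tr\Sigma_p(i,j)=0$ for all integers $i$, $j$. Then
\[
\Tr(rH(w))=\Tr(sH(w))=0
\]
for every generator $w$ of $\langle\alpha,\beta\rangle$.
\end{corollary}

\begin{proof}
Every pair of residues that together generate $\Z/M\Z$ can be represented by
coprime odd positive integers $(i_0,j)$. Indeed, choose $i_0$ odd and positive in
the first class, and then choose $j$ in the second class and congruent to $1$
modulo each prime that divides $2i_0$ but not $M$. Fix such representatives for
each of these finitely many pairs, and let $N$ be a common multiple of the numbers
$4Mi_0j$.

By hypothesis we can find two distinct odd primes $p$, $p'>M$ as in the statement
with $p\equiv p'\pmod N$. Then $e=\ord_2(p-p')\ge2$. Given a generator $w$, let
$z$ be the generator with $z^p=w$. The equations
\[
z^{2^{e-1}i_0}=\alpha^{-1},\qquad z^j=\beta^{-1}
\]
determine $i_0$ and $j$ modulo $M$, and these two residues generate $\Z/M\Z$. Take
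the representatives fixed above. By Proposition~\ref{prop:compare}, with
$i=2^{e-1}i_0$,
\[
\Tr(rH(w))=\Tr\Sigma_p(i,j)+\Tr\Sigma_{p'}(i,j)=0 .
\]
The assertion for $s$ follows on exchanging $(\alpha,r,i)$ with $(\beta,s,j)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:odd}}\label{sec:odd}

\subsection{Quadratic fields}
Let $d=2$, so that $k=\F_4$. Scale the solution so that $a$, $b$, $c$ are units at
$\mP$, and use the notation of \eqref{eqn:data}. Since $\alpha^p+\beta^p=1$, the
elements $\alpha$ and $\beta$ are the two elements of order $3$ in $k^\times$.
Thus $\alpha\beta=1$ and $M=3$.

Let $\nu$ be the homomorphism $\Tr\circ\,\delta$. As $\nu(-1)=\Tr(1)=0$, we have
\[
\Tr(r)=\nu(a/c),\qquad\Tr(s)=\nu(b/c),\qquad\Tr(r+s)=\nu(a/b).
\]
We show that one of these three traces vanishes, and that which one depends only
on $p$.

Suppose first that $p\equiv2\pmod3$. The group $(\ZK/4\ZK)^\times$ has exponent
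$6$, so $u\equiv1/t$ and $v\equiv1/(1-t)$ modulo $4$. Hence
\[
1-u\equiv\frac{t-1}{t},\qquad1-v\equiv\frac{t}{t-1}\pmod4 .
\]
It follows that $\Sigma_1(i,j)=\delta(1-u)\delta(1-v)=(1+r+s)^2$.
Proposition~\ref{prop:recip} gives $\Tr(r+s)=0$.

Suppose next that $p\equiv1\pmod3$. Put $e=\ord_2(p-1)$ and $i=2^{e-1}$. Choose
$j=\pm1$ with $j\equiv-i\pmod3$, and choose $z\in k^\times$ with
$z^i=\alpha^{-1}$. Then $z^j=\alpha=\beta^{-1}$. Moreover $z^p$ has order $3$, so
$H(z^p)=1$. We apply Proposition~\ref{prop:compare} with $n=p$, $n'=1$ and
$i_0=1$. By Proposition~\ref{prop:recip}, we find that $\Tr(r+s)=0$ if $e=1$, and
that $\Tr(r)=0$ if $e\ge2$.

Every permutation of $(a,b,c)$ is an odd solution with the same exponent. So in
all cases $\nu(a)=\nu(b)=\nu(c)$. Hence $\Tr(r)=\Tr(s)=0$, which means that $r$,
$s\in\F_2$. The element $\theta=D(\alpha^p)$ is not in $\F_2$, so
\eqref{eqn:quad} forces $r=s=1$. Therefore $t\equiv-[\bar t\,]\pmod4$. As
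$[\bar t\,]$ is a primitive cube root of unity, $t^2-t+1\equiv0\pmod4$. This
proves part (i).

\subsection{Fields of odd degree}
We need two lemmas.

\begin{lemma}\label{lem:module}
Let $f>1$ be a power of an odd prime $\ell$, and suppose that $2$ is a primitive
root modulo $f$. Let $R=\F_2[X]/(X^f-1)$ and $\tau=X^{f/\ell}$, and let $R^\tau$
be the submodule fixed by $\tau$. Then $R=R^\tau\oplus(\tau-1)R$, and every
submodule not contained in $R^\tau$ contains $(\tau-1)R$.
\end{lemma}

\begin{proof}
The decomposition holds because $\tau$ has odd order. The module $(\tau-1)R$ is
isomorphic to $\F_2[X]/(\Phi_f)$, where $\Phi_f$ is the cyclotomic polynomial. It
is simple, since $\Phi_f$ is irreducible modulo $2$. If a submodule $V$ is not
contained in $R^\tau$, then $(\tau-1)V$ is non-zero, and so it equals $(\tau-1)R$.
\end{proof}

\begin{lemma}\label{lem:span}
Let $k_0$ be an extension of $\F_2$ of admissible degree $f$. Let $\Gamma$ be a
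subgroup of $k_0^\times$ that generates $k_0$ as a field, and let $V$ be the
$\F_2$-span of the $H(w)$ as $w$ runs over the generators of $\Gamma$. Then the
orthogonal complement of $V$ for the trace form lies in a proper subfield of
$k_0$.
\end{lemma}

\begin{proof}
Suppose $2^f-1$ is prime. Then every $w\in k_0\setminus\F_2$ generates $\Gamma$.
The map $D$ permutes $k_0\setminus\F_2$, so $H=D+D^2$ takes every non-zero value
of trace zero. Hence $V^\perp=\F_2$.

Otherwise $f$ is as in Lemma~\ref{lem:module}. By the normal basis theorem
$k_0\cong R$, with $X$ acting as the Frobenius map. Here $R^\tau$ corresponds to
the subfield $k_1$ of index $\ell$. The space $V$ is a submodule, because
$H(w)^2=H(w^2)$. A generator $w$ of $\Gamma$ has degree $\ell\ge3$ over $k_1$, but
degree at most $2$ over $\F_2(H(w))$. Thus $V\not\subseteq k_1$. By
Lemma~\ref{lem:module} we have $V\supseteq(\tau-1)k_0$. As $\tau$ preserves the
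trace form, $V^\perp\subseteq k_1$.
\end{proof}

We now prove part (ii) of the theorem. Fix an admissible $d$ and a field $k$ with
$2^d$ elements. Suppose that for infinitely many primes $p$ there is an odd
solution with exponent $p$ over some field of degree $d$ in which $2$ is inert.
The field may vary with $p$, and in each case we identify its residue field at $2$
with $k$. There are only finitely many quadruples $(\alpha,\beta,r,s)$, so one of
them is attached to solutions for infinitely many $p$. By
Proposition~\ref{prop:recip} and Corollary~\ref{cor:orth},
\begin{equation}\label{eqn:orth}
\Tr(rH(w))=\Tr(sH(w))=0
\end{equation}
for every generator $w$ of $\Gamma=\langle\alpha,\beta\rangle$.

Let $k_0=\F_2(\alpha,\beta)$. As $\alpha\ne1$, its degree is a divisor of $d$
greater than $1$, and so it is admissible. Let $r_0$ and $s_0$ be the traces of
$r$ and $s$ from $k$ to $k_0$. By \eqref{eqn:orth} and Lemma~\ref{lem:span}, both
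lie in a proper subfield $k_1$ of $k_0$.

Choose one of our primes with $p>2^d$, and put $\theta=D(\alpha^p)$. Then $\alpha$
is a power of $\alpha^p$, and $\beta$ is a power of $\beta^p=1+\alpha^p$. Hence
$k_0=\F_2(\alpha^p)=\F_2(\theta)$. Since $[k:k_0]$ is odd, taking the trace of
\eqref{eqn:quad} to $k_0$ gives
\[
r_0\theta^2+\theta+s_0=0 .
\]
This is a non-zero polynomial equation for $\theta$ over $k_1$, so
$[k_0:k_1]\le2$. But $[k_0:k_1]$ is odd and greater than $1$. This contradiction
completes the proof of Theorem~\ref{thm:odd}.

\section{Proof of Theorem~\ref{thm:five}}\label{sec:five}

Let $K=\Q(\sqrt5)$. Every $n\ge4$ is divisible by $4$, $6$, $9$ or a prime
$p\ge5$. Aigner \cite{Aig1,Aig2} showed that there are no non-trivial solutions in
quadratic fields for $n=6$ or $9$, and that for $n=4$ they occur only in
$\Q(\sqrt{-7})$. The exponents $5$ and $7$ are covered by
\cite[Theorem 5.1]{GR}; see also \cite[Corollaire 1]{Kraus}.

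So let $(a,b,c)$ be a non-trivial solution to \eqref{eqn:Fermat} with $p\ge11$. As
$K$ has class number one, we may take $a$, $b$, $c$ to be coprime elements of
$\ZK$. Write $A=a^p$, $B=b^p$, $C=c^p$, and consider the Frey curve
\begin{equation}\label{eqn:Frey}
E\;:\;Y^2=X(X-A)(X+B).
\end{equation}
Its invariants are $c_4=16(A^2+AB+B^2)$ and $\Delta=16(ABC)^2$. At every odd prime
$\fq$ this model is minimal and semistable, and $p\mid\ord_\fq(\Delta)$. Permuting
$a$, $b$, $c$, or multiplying them by a common unit, replaces $E$ by a quadratic
twist.

Kraus \cite[Lemme 3]{Kraus} showed that after such a normalization the conductor
of $E$ has exponent $1$, $2$ or $3$ at $\mP$. The exponent $3$ leads to the
newform of level $\mP^3$, which is the obstruction. Theorem~\ref{thm:odd} removes
this case.

\begin{lemma}\label{lem:cond}
After permuting $a$, $b$, $c$ and multiplying them by a common unit, the exponent
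of $\mP$ in the conductor of $E$ is at most $2$.
\end{lemma}

\begin{proof}
The group $(\ZK/4\ZK)^\times$ has order $12$, and it is generated by $-1$ and
$(1+\sqrt5)/2$. Since $p\nmid12$, scaling the solution by a unit can multiply
$(A,B,C)$ by any prescribed element of this group.

Suppose the solution is even. We may assume that $2\mid b$ and
$A\equiv-1\pmod4$. Then $E$ has the integral model
\[
Y^2+XY=X^3+\frac{B-A-1}{4}X^2-\frac{AB}{16}X .
\]
Its invariant $c_4=A^2+AB+B^2$ is prime to $\mP$, so $E$ is semistable at $\mP$.

Suppose the solution is odd. By Theorem~\ref{thm:odd}(i),
\[
A^2+AB+B^2=A^2+AC+C^2\equiv0\pmod4 .
\]
Over $K_\mP$ the curve $E$ has the model $Y^2=X^3+a_4X+a_6$, where
\[
a_4=-\frac{A^2+AB+B^2}{3},\qquad a_6=\pm\frac{(A-B)(B-C)(C-A)}{27}.
\]
Thus $4\mid a_4$, and $a_6$ is a unit. Scaling can multiply $a_6$ by any cube in
$(\ZK/4\ZK)^\times$, for instance by $a_6^3$. So we may assume that
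$a_6=\sigma^2+4\gamma$, with $\sigma$ a unit and $\gamma$ integral. Let $\pi^3=2$.
Replacing $(X,Y)$ by $(\pi^2X,\,2Y+\sigma)$ gives the integral model
\[
Y^2+\sigma Y=X^3+\frac{a_4\pi^2}{4}X+\gamma
\]
over $K_\mP(\pi)$. Its reduction is non-singular because $\sigma$ is a unit. So
$E$ acquires good reduction over a tamely ramified extension of $K_\mP$, and its
conductor exponent is at most $2$.
\end{proof}

The curve $E$ is modular, as is every elliptic curve over a real quadratic field
\cite{FLS}. Its mod $p$ representation $\overline\rho_{E,p}$ is irreducible for
$p\ge11$, by \cite[Section 6, Proposition]{Kraus}. The prime $p$ is unramified in
$K$, and $\Q(\zeta_p)^+\not\subseteq K$. We have seen that $E$ is semistable at
each odd prime, with minimal discriminant of valuation divisible by $p$. These are
the hypotheses of the level lowering theorem of Fujiwara, Jarvis and Rajaei, in
the form given in \cite[Theorem 7]{FS}. By that theorem and Lemma~\ref{lem:cond},
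$\overline\rho_{E,p}$ arises from a cuspidal Hilbert newform over $K$ of parallel
weight $2$ and level dividing $\mP^2$.

There is no such newform. Indeed $\mP^2$ has norm $16$, whereas the first level at
which a cusp form of parallel weight $2$ occurs has norm $31$; see \cite{Dem}, and
also \cite[Section 7.1]{Kraus}. This proves Theorem~\ref{thm:five}.

\section{Proof of Theorem~\ref{thm:crit}}\label{sec:crit}

Let $(a,b,c)$ be a non-trivial solution to \eqref{eqn:Fermat} with $p$ large. As
in \cite{FS} and \cite{SS}, scale it so that $a$, $b$, $c$ are integral and
generate one of a fixed finite set of odd prime ideals representing the class
group. Let $E$ be the Frey curve \eqref{eqn:Frey}.

By Theorem~\ref{thm:odd}(ii) the solution is even. So $\mP$ divides exactly one of
$a$, $b$, $c$, and
\[
\ord_\mP(j(E))=8-2p\ord_\mP(abc).
\]
This is negative and prime to $p$. Let $I_\mP$ be an inertia group at $\mP$. By
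the theory of the Tate curve \cite[Lemma 5.1]{SS},
\begin{equation}\label{eqn:inertia}
E\text{ is potentially multiplicative at }\mP,\qquad
p\mid\#\overline\rho_{E,p}(I_\mP).
\end{equation}

For large $p$ there is an elliptic curve $E'/K$ with full $2$-torsion and
potentially good reduction away from $\mP$, such that
$\overline\rho_{E,p}\sim\overline\rho_{E',p}$. If $K$ is totally real, this is
\cite[Theorem 9]{FS}, which is unconditional in odd degree. Otherwise it is
\cite[Proposition 7.1]{SS}, which assumes the two conjectures. That proposition is
stated for fields having a prime of degree one above $2$. However, its proof uses
this hypothesis only through \cite[Lemma 5.2]{SS}, whose conclusion is precisely
\eqref{eqn:inertia}.

At a prime of potentially good reduction not dividing $p$, the image of inertia
has order dividing $24$. So \eqref{eqn:inertia} shows that $\ord_\mP(j(E'))<0$.
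Let $\lambda\in K$ be a Legendre parameter of $E'$, and put $\mu=1-\lambda$. Then
\[
j(E')=2^8\,\frac{(1-\lambda\mu)^3}{(\lambda\mu)^2}.
\]
For a prime $\fq$ put
$m_\fq=\max\{\lvert\ord_\fq(\lambda)\rvert,\lvert\ord_\fq(\mu)\rvert\}$. The
formula shows that $\ord_\fq(j(E'))\ge8\ord_\fq(2)-2m_\fq$, with equality if
$m_\fq>0$. Hence $m_\fq=0$ for $\fq\ne\mP$, and $m_\mP>4$. This contradicts the
hypothesis on \eqref{eqn:sunit}, and proves the first assertion of the theorem.

The second assertion is the following lemma. The descent in its proof is due to
Freitas, Kraus and Siksek \cite{FKS1}.

\begin{lemma}
Let $2$ be inert in $K$. Suppose that $K$ has odd narrow class number, or that $K$
is totally real with units of all signatures. Then every solution to
\eqref{eqn:sunit} has
$\max\{\lvert\ord_\mP(\lambda)\rvert,\lvert\ord_\mP(\mu)\rvert\}\le4$.
\end{lemma}

\begin{proof}
We first show that a unit $\mu\equiv1\pmod4$ is a square. The extension
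$K(\sqrt\mu)/K$ is unramified at all finite primes, which settles the case of odd
narrow class number. In the other case, let $\varepsilon$ be a unit that is
negative at exactly one given real place. The symbol $(\mu,\varepsilon)$ is
trivial at all finite primes. By Hilbert reciprocity, $\mu$ is positive at the
given place. So $\mu$ is totally positive. The group of units modulo squares has
order $2^d$ and maps onto the group of signatures, so $\mu$ is a square.

By Siegel's theorem, \eqref{eqn:sunit} has finitely many solutions. Choose one for
which the maximum $m$ in the statement is as large as possible, and suppose
$m\ge5$. The substitutions $(\lambda,\mu)\mapsto(\mu,\lambda)$ and
$(\lambda,\mu)\mapsto(1/\lambda,-\mu/\lambda)$ preserve $m$, so we may assume that
$\ord_\mP(\lambda)=m$. Then $\mu$ is a unit congruent to $1$ modulo $4$, so
$\mu=\eta^2$ for some unit $\eta$. The integers $1-\eta$ and $1+\eta$ have product
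$\lambda$ and sum $2$. They are therefore $S$-units, and we may choose the sign of
$\eta$ so that their valuations at $\mP$ are $m-1$ and $1$ respectively. Now
\[
\lambda'=\left(\frac{1-\eta}{1+\eta}\right)^2,\qquad
\mu'=\frac{4\eta}{(1+\eta)^2}
\]
is a solution to \eqref{eqn:sunit} with $\ord_\mP(\lambda')=2m-4>m$. This
contradicts the choice of $m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aig1} A. Aigner, \emph{\"Uber die M\"oglichkeit von $x^4+y^4=z^4$ in
quadratischen K\"orpern}, Jahresber. Deutsch. Math.-Verein. \textbf{43} (1934).

\bibitem{Aig2} A. Aigner, \emph{Die Unm\"oglichkeit von $x^6+y^6=z^6$ und
$x^9+y^9=z^9$ in quadratischen K\"orpern}, Monatsh. Math. \textbf{61} (1957).

\bibitem{CES} I. Chen, A. Efemwonkieke and D. Sun, \emph{Fermat's Last Theorem
over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$}, arXiv:2203.07870.

\bibitem{CS} I. Chen and S. Siksek, \emph{Perfect powers expressible as sums of
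two cubes}, J. Algebra \textbf{322} (2009).

\bibitem{Dem} L. Demb\'el\'e, \emph{Explicit computations of Hilbert modular forms
on $\Q(\sqrt5)$}, Experiment. Math. \textbf{14} (2005).

\bibitem{DG} L. Dieulefait and F. Golfieri Madriaga, \emph{On Fermat's Last
Theorem over the $\Z_3$-extension of $\Q$ and other fields}, arXiv:2507.16883.

\bibitem{FK} N. Freitas and A. Kraus, \emph{Asymptotic Fermat over almost all real
quadratic fields}, arXiv:2612.28053.

\bibitem{FKS1} N. Freitas, A. Kraus and S. Siksek, \emph{Class field theory,
Diophantine analysis and the asymptotic Fermat's Last Theorem}, Adv. Math.
\textbf{363} (2020); arXiv:1902.07798.

\bibitem{FKS2} N. Freitas, A. Kraus and S. Siksek, \emph{On asymptotic Fermat over
$\Z_p$-extensions of $\Q$}, Algebra Number Theory \textbf{14} (2020);
arXiv:2003.04029.

\bibitem{FLS} N. Freitas, B. V. Le Hung and S. Siksek, \emph{Elliptic curves over
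real quadratic fields are modular}, Invent. Math. \textbf{201} (2015).

\bibitem{FS} N. Freitas and S. Siksek, \emph{The asymptotic Fermat's Last Theorem
for five-sixths of real quadratic fields}, Compos. Math. \textbf{151} (2015);
arXiv:1307.3162.

\bibitem{FS2} N. Freitas and S. Siksek, \emph{Fermat's Last Theorem over some
small real quadratic fields}, Algebra Number Theory \textbf{9} (2015).

\bibitem{GR} B. H. Gross and D. E. Rohrlich, \emph{Some results on the
Mordell--Weil group of the Jacobian of the Fermat curve}, Invent. Math.
\textbf{44} (1978).

\bibitem{JM} F. Jarvis and P. Meekin, \emph{The Fermat equation over
$\Q(\sqrt2)$}, J. Number Theory \textbf{109} (2004).

\bibitem{Kraus} A. Kraus, \emph{Sur le th\'eor\`eme de Fermat sur $\Q(\sqrt5)$},
Ann. Math. Qu\'e. \textbf{39} (2015); numbering as in arXiv:1410.2420.

\bibitem{RG} H. Rademacher and E. Grosswald, \emph{Dedekind Sums}, Carus
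Mathematical Monographs \textbf{16}, 1972.

\bibitem{Ross} R. Ross, \emph{$K_2$ of Fermat curves with divisorial support at
infinity}, Compositio Math. \textbf{91} (1994).

\bibitem{SS} M. H. \c{S}eng\"un and S. Siksek, \emph{On the asymptotic Fermat's
Last Theorem over number fields}, Comment. Math. Helv. \textbf{93} (2018),
359--375.

\bibitem{Serre} J.-P. Serre, \emph{Local Fields}, Graduate Texts in Mathematics
\textbf{67}, Springer, 1979.

\bibitem{Ter} G. Terjanian, \emph{Sur l'\'equation $x^{2p}+y^{2p}=z^{2p}$},
C. R. Acad. Sci. Paris \textbf{285} (1977).

\end{thebibliography}

\end{document}
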